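\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}

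\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Horocycle orbits at prime times over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a function field analogue of Margulis' conjecture on horocycle orbits at prime times. Let $q$ be odd and larger than an absolute constant, and let $\Gamma\leq\SL_2(\F_q((1/t)))$ be $\SL_2(\F_q[t])$ or, more generally, the norm one group of a quaternion order over $\F_q[t]$. When $\Gamma$ is cocompact, every horocycle orbit equidistributes along the prime polynomials, with a power saving. In the modular case the same equidistribution holds, with an explicit rate, for every orbit that is not compact. There is no exceptional set and no Diophantine condition.
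\end{abstract}

\subjclass[2020]{37A17, 37A44, 11T55, 20E08, 14F20}
\maketitle

\section{Introduction}

On a finite volume quotient of $\SL_2(\mathbb R)$, each horocycle orbit is periodic or equidistributed \cite{Fur,DS}. Margulis conjectured that the dichotomy persists when the orbit is sampled only at prime times (see \cite{Gor,SU}). The difficulty is to treat \emph{every} starting point, and to our knowledge this has not been done for any lattice. Sarnak and Ubis \cite{SU} bounded the limit measures on the modular surface by a multiple of the Haar measure. Bourgain, Sarnak and Ziegler \cite{BSZ} proved disjointness from the M\"obius function. Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} obtained equidistribution along products of two primes, for the modular group and for cocompact arithmetic lattices.

Horospherical dynamics has a parallel theory in which the hyperbolic plane is replaced by a tree. Ciobotaru, Finkelshtein and Sert \cite{CFS1,CFS2} proved the theorems of Furstenberg, Hedlund and Dani--Smillie for large groups of tree automorphisms, and asked in \cite{CFS1} for number theoretic counterparts of the theory. The basic linear example is $\SL_2$ over a field of Laurent series (see also \cite{Moh,Kwo}). There the horospherical group contains a polynomial ring, which plays the role of the integer times, and so Margulis' question makes sense.

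In this paper we answer it for the standard arithmetic quotients, over all sufficiently large finite fields of odd characteristic.

\subsection{Main results}

Let $A=\F_q[t]$, $K=\F_q((1/t))$, $G=\SL_2(K)$ and $u(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. Let $\cD\subset\Mat_2(K)$ be an $A$-order in a quaternion algebra over $\F_q(t)$ that is split by $K$. The group $\Gamma=\cD\cap G$ is a lattice in $G$. We say that $\Gamma$ is of \textbf{compact type} if the algebra is a division algebra, and of \textbf{modular type} if $\cD\subset\Mat_2(A)$. The second class contains $\SL_2(A)$ and the Hecke congruence subgroups.

Put $X=G/\Gamma$ and let $m_X$ be its invariant probability measure. We write $C_c^\infty(X)$ for the locally constant functions of compact support, and $\cP_n$ for the set of monic irreducible polynomials of degree $n$.

\subsubsection{Compact quotients}
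Our first result strengthens unique ergodicity.

\begin{mthm}[Prime orbits in compact quotients]\label{thm.compact}
There is an absolute constant $q_0$ with the following property. Let $q\geq q_0$ be odd, let $\Gamma$ be of compact type and let $F\in C_c^\infty(X)$. Then there is $C>0$ such that for every $x\in X$ and every $n\geq1$,
\[
\Big|\frac1{|\cP_n|}\sum_{\fp\in\cP_n}F(u(\fp)x)-\int_XF\,dm_X\Big|\leq Cq^{-n/100}.
\]
\end{mthm}

\subsubsection{Modular quotients}
If $\Gamma$ is of modular type, there are compact orbits, and any rate must reflect how closely the orbit of $x$ follows one of them. For $x=\tilde x\Gamma$ set
\[
R_n(x)=\min\big\{\max(|v_1|,\,q^n|v_2|)\ :\ (v_1,v_2)\in\tilde xA^2\setminus\{0\}\big\},
\]
where $|s|=q^{\deg s}$. This sequence is non-decreasing. It is bounded exactly when $\tilde xA^2$ contains a nonzero horizontal vector, that is, when $u(K)x$ is compact.

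\begin{mthm}[Prime orbits in modular quotients]\label{thm.modular}
Let $q\geq q_0$ be odd, let $\Gamma$ be of modular type and let $F\in C_c^\infty(X)$. Then there is $C>0$ such that for every $x\in X$ and every $n\geq1$,
\[
\Big|\frac1{|\cP_n|}\sum_{\fp\in\cP_n}F(u(\fp)x)-\int_XF\,dm_X\Big|\leq CR_n(x)^{-1/200}.
\]
\end{mthm}

Together, the two theorems give the analogue of Margulis' conjecture.

\begin{corollary}\label{cor.margulis}
Let $q\geq q_0$ be odd and let $\Gamma$ be of either type. For every $x\in X$, either $u(K)x$ is compact, or the sets $\{u(\fp)x:\fp\in\cP_n\}$ equidistribute to $m_X$ as $n\to\infty$.
\end{corollary}

\begin{example}
Take $\Gamma=\SL_2(A)$, $n=2m$ and $x=\diag(t^m,t^{-m})\Gamma$, so that $R_n(x)=q^m$. For $f=\sum f_it^i$, the point $u(f)x$ lies in $\SL_2(\F_q[[1/t]])\Gamma$ if and only if the Toeplitz matrix $(f_{m+i-j})_{0\leq i,j<m}$ is invertible. That set has measure $1-1/q$. So the Toeplitz matrix of a random prime of degree $2m$ is invertible with probability $1-1/q+O(q^{-m/200})$.
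\end{example}

\begin{remark}
1. The field $\F_q$ is fixed and $n$ tends to infinity. The constant $q_0$ is effective and independent of $\Gamma$ and $F$, but it is very large. We have not optimized the exponents.

2. We prove nothing for small or even $q$, for non-arithmetic lattices, or over $\mathbb R$. The nonlinear groups of \cite{CFS1} have no distinguished set of prime times.
\end{remark}

\subsubsection{The method}
A monic polynomial of degree $n$ is prime when Frobenius permutes its roots cyclically. So the count of primes $\fp$ with $u(\fp)x$ in a small open set is a twisted point count on a variety $V_1$ with an action of $S_n$. It suffices to show that $S_n$ acts trivially on the cohomology of $V_1$ in a long range of top degrees. This strategy comes from work of Hast and Matei \cite{HM} and of Sawin \cite{Saw} on short intervals. In that work the variety is an explicit complete intersection with a small singular locus.

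Here $V_1$ is a fibre of a map from the space of roots to a moduli stack of bundles on $\Pone$, and the new steps concern this map. We use the rescaling of $t$ to extend it to an equivariant map on a cone. We show that its critical locus has codimension about $\frac13\log_qR_n(x)$ or more, by counting Higgs fields on the most degenerate fibre. A depth estimate then shows that the relevant cohomology is a quotient of a stalk at the vertex of the cone, where $S_n$ acts trivially.

This argument loses a factor $C_0^n$, so it is of no use when $R_n(x)$ is a very small power of $q^n$. In that range the orbit stays close to compact horocycles, and we use Fourier expansion and exponential sums over primes. The division into these two ranges is modelled on \cite{SU}.

\subsubsection{Organization of the article}
Section \ref{sec.general} contains notation and background. In Section \ref{sec.main} we deduce the theorems from two propositions. The geometric one is proved in Section \ref{sec.geom}, using a bound on the critical locus which is established in Section \ref{sec.crit}. Section \ref{sec.cusp} treats orbits close to compact horocycles.

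\section{General facts}\label{sec.general}

\subsection{Basic notation}\label{sub.notation}
From now on $q$ is odd, $\F=\F_q$, $\tau=1/t$ and $O=\F[[\tau]]$. For a Laurent series $s$ in $\tau$ over any extension of $\F$, we put $|s|=q^{\deg s}$. We write $\{s\}$ for the part of $s$ involving positive powers of $\tau$, and $\res s$ for the coefficient of $\tau$. Vectors and matrices carry the maximum norm.

Fix a nontrivial character $\psi$ of $\F$ and let $e(s)=\psi(\res s)$. If $J\geq1$ is a power of $q$, then
\begin{equation}\label{eq.orth}
\sum_{h\in A,\ |h|<J}e(sh)=\begin{cases}J&\text{if }|\{s\}|<1/J,\\0&\text{otherwise.}\end{cases}
\end{equation}
An \textbf{interval} of length $J$ is a coset of $\{h\in A:|h|<J\}$. The set of monic polynomials of degree $n$ is $\cM_n$. The von Mangoldt, M\"obius and Euler functions of $A$ are $\Lambda,\mu,\varphi$. Implied constants may depend on $q$, $\cD$ and the test function $F$, but not on $x$ or $n$.

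Let $a=\diag(t,\tau)$, $d_n=\diag(t^n,1)$, and for $r\geq1$ let $G_r$ be the kernel of $\SL_2(O)\to\SL_2(O/\tau^r)$. A function on $X$ has \textbf{level} $r$ if it is $G_r$-invariant.

In the modular case $\cD$ contains $A+N\Mat_2(A)$ for some monic $N$. Passing to a finite cover of $X$, we assume that $\cD=A+N\Mat_2(A)$. Then $\Gamma$ is normal in $\SL_2(A)$ and contains $u(NA)$. By reduction theory \cite[Ch.~II]{Ser}, for $x=\tilde x\Gamma$ we can write
\begin{equation}\label{eq.reduction}
d_n^{-1}\tilde x=k\,\diag(\tau^{n-L},\tau^L)\,\gamma',\qquad k\in\SL_2(O),\quad\gamma'\in\SL_2(A),
\end{equation}
with an integer $L\leq n/2$. Comparing shortest vectors gives $q^L=R_n(x)$. We choose $\tilde x$ so that $\gamma'$ lies in a fixed set of representatives for $\SL_2(A)/\Gamma$. The \textbf{height} $h(x)\geq0$ is defined by letting $q^{-h(x)}$ be the norm of a shortest nonzero vector of $\tilde xA^2$. The stabilizer of $x$ in $\SL_2(O)$ has order $\ll q^{2h(x)}$.

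In the compact case we choose $\tilde x$ in a fixed compact set, and put $L=\lfloor n/2\rfloor$ and $h(x)=0$.

\subsection{Horocycle averages}
The orthogonal complement of the constants in $L^2(X)$ is a tempered representation of $G$. This follows from Drinfeld's theorem \cite{Dri} and the Jacquet--Langlands correspondence \cite{JL}. By \cite{CHH}, functions $F_1,F_2$ of level $r$ in this complement satisfy
\begin{equation}\label{eq.mixing}
|\langle gF_1,F_2\rangle|\ll q^{3r}\,\frac{1+\log\|g\|}{\|g\|}\,\|F_1\|_2\|F_2\|_2\qquad(g\in G).
\end{equation}
The next lemma combines Margulis' thickening argument with Venkatesh's use of van der Corput's inequality \cite{Ven}.

\begin{lemma}\label{lem.twisted}
Let $F\in C_c^\infty(X)$ and $F_0=F-\int F\,dm_X$. For $y\in X$, $m\geq0$ and $\theta\in K$, put $\Delta=(m+1)q^{h(y)-m}$. Then
\[
\int_OF_0(a^mu(\sigma)y)\,e(\theta\sigma)\,d\sigma\ll\Delta^{1/36}.
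\]
\end{lemma}

\begin{proof}
Let first $H$ be a bounded function of level $r'$. Let $B$ be the lower triangular subgroup of $G_{r'}$, so that $a^mBa^{-m}\subset G_{r'}$. The set $J=Bu(O)$ is a compact open subgroup, and $m_X(Jy)\gg q^{-2r'-2h(y)}$. The integral of $H(a^mu(\sigma)y)$ over $O$ is the average of $H(a^m\cdot)$ over $Jy$. So \eqref{eq.mixing} gives
\begin{equation}\label{eq.thick}
\int_OH(a^mu(\sigma)y)\,d\sigma=\int H\,dm_X+O(q^{4r'}\Delta\|H\|_\infty).
\end{equation}

We may assume $\Delta<1$. Let $F$ have level $r$ and let $i=\lfloor\frac19\log_q(1/\Delta)\rfloor\leq m$. Translating $\sigma$ by $\tau^{2m}b$ with $|b|\leq q^i$, we may replace $F_0$ in the statement by
\[
F_1=q^{-i}\int_{|b|\leq q^i}e(\theta\tau^{2m}b)\,F_0(u(b)\,\cdot\,)\,db .
\]
The function $H=|F_1|^2$ is bounded and has level $r+2i$. By \eqref{eq.mixing}, its integral is $\ll(i+1)^2q^{-i}$. By Cauchy--Schwarz and \eqref{eq.thick}, the square of the quantity to be bounded is $\ll q^{-i/2}+q^{8i}\Delta\ll\Delta^{1/18}$.
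\end{proof}

\begin{corollary}\label{cor.integers}
For $F\in C_c^\infty(X)$,
\[
q^{-n}\sum_{f\in\cM_n}F(u(f)x)=\int F\,dm_X+O\big((nq^{-L})^{1/36}\big).
\]
\end{corollary}

\begin{proof}
Let $F$ have level $r$. The average of $F_0(u(f)x)$ over $\cM_n$ is the sum, over $\nu\in A$ with $\deg\nu\leq r-2$, of the averages of $F_0(u(s)x)e(\nu s)$ over the ball $|s-t^n|<q^n$. Divide this ball into balls $s_0+t^{2m}O$ with $m=\lfloor(n-1)/2\rfloor$. We have $u(s_0+t^{2m}\sigma)x=a^mu(\sigma)y$ for $y=a^{-m}u(s_0)x$. By \eqref{eq.reduction}, $h(y)=n/2-L+O(1)$, and this also holds in the compact case. Now apply Lemma \ref{lem.twisted}.
\end{proof}

\subsection{Primes in progressions and intervals}
For monic $Q$, let $\Lambda_Q(f)$ be $|Q|/\varphi(Q)$ if $(f,Q)=1$, and $0$ otherwise.

\begin{lemma}\label{lem.RH}
Let $J\geq1$ be a power of $q$ with $|Q|J\leq q^n$. Suppose $w:\cM_n\to\mathbb C$ satisfies $|w|\leq1$ and $w(f+Qh)=w(f)$ for $|h|<J$. Then
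\[
\sum_{f\in\cM_n}(\Lambda(f)-\Lambda_Q(f))w(f)\ll n\,(q^n/J)^{1/2}\Big(\sum_f|w(f)|^2\Big)^{1/2}+n.
\]
\end{lemma}

\begin{proof}
The $f$ not coprime to $Q$ contribute $O(n)$. Write $q^l=q^n/(|Q|J)$. On the remaining $f$, the function $w$ factors through the map $f\mapsto(f,\tau^nf)$ to
\[
\Omega=(A/Q)^\times\times(1+\tau O)/(1+\tau^{l+1}O),
\]
whose fibres have size $J$. Expand $w=\sum\hat w(\chi)\chi$ in characters of $\Omega$. By Cauchy--Schwarz and Parseval, $\sum|\hat w(\chi)|\leq(\sum|w|^2/J)^{1/2}$. The trivial character contributes $\sum\Lambda_Qw+O(n)$ to $\sum\Lambda w$. For the others, Weil's theorem gives $|\sum_{f\in\cM_n}\Lambda(f)\chi(f)|\leq nq^{n/2}$; see \cite{Rhi}.
\end{proof}

\subsection{Facts from \'etale cohomology}\label{sub.etale}
Cohomology is taken over $\overline\F$, with coefficients in $\Ql$ for a prime $\ell\nmid q$. We use the perverse $t$-structure of \cite{BBD}. On a smooth variety of dimension $D$, the sheaf $\Ql$ lies in ${}^pD^{\geq D}$.

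\smallskip
\noindent(E1) If $\iota$ is quasi-finite, then $R\iota_*$ preserves ${}^pD^{\geq j}$ \cite[2.2.5]{BBD}.

\smallskip
\noindent(E2) If $f:Z\to M$ is any morphism of smooth varieties, then $f^*$ maps ${}^pD^{\geq j}(M)$ to ${}^pD^{\geq j+\dim Z-\dim M}(Z)$. Indeed, pullback to $Z\times M$ raises the bound by $\dim Z$. The graph of $f$ is locally cut out by $\dim M$ equations, and each lowers the bound by at most one \cite[4.1.10]{BBD}.

\smallskip
\noindent(E3) If $\cK\in{}^pD^{\geq j}(Z)$ and $W\subset Z$ is closed, then $H^i_W(Z,\cK)=0$ for $i<j-\dim W$. This follows from the definition of the $t$-structure.

\smallskip
\noindent(E4) If a constructible complex $\cK$ on an affine space $Z$ is equivariant for the scaling action of $\Gm$, then restriction $H^i(Z,\cK)\to H^i(\cK_0)$ to the origin is an isomorphism \cite[Cor.~1]{Spr}, \cite[Lemma 6]{Bra}.

\smallskip
\noindent(E5) Let $\psi_m=\psi\circ\tr_{\F_{q^m}/\F}$, and let $P$ be a polynomial of degree at most $4$ in $M$ variables over $\F$. There are complex numbers $\alpha_j$ and signs $\epsilon_j$, at most $C_1^M$ of them with $C_1$ absolute, such that $\sum_{v\in\F_{q^m}^M}\psi_m(P(v))=\sum_j\epsilon_j\alpha_j^m$ for all $m\geq1$ \cite{Bom}.

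\section{Proof of Theorems \ref{thm.compact} and \ref{thm.modular}}\label{sec.main}

The following two propositions hold for every odd $q$ and every $F\in C_c^\infty(X)$.

\begin{proposition}[Geometric estimate]\label{prop.geom}
There is an absolute constant $C_0$ such that, for $\Gamma$ of either type and $L\geq0$,
\[
q^{-n}\sum_{f\in\cM_n}(\Lambda(f)-1)F(u(f)x)\ll C_0^n\,q^{-L/6}.
\]
\end{proposition}

\begin{proposition}[Orbits close to compact horocycles]\label{prop.cusp}
If $\Gamma$ is of modular type and $0\leq L\leq10^{-7}n$, then
\[
q^{-n}\sum_{f\in\cM_n}\Lambda(f)F(u(f)x)=\int F\,dm_X+O(q^{-L/200}).
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm.compact} and \ref{thm.modular}]
Let $q_0=C_0^{12\cdot10^7}$. If $L\geq10^{-7}n$, then $C_0^n\leq q^{L/12}$. Proposition \ref{prop.geom} and Corollary \ref{cor.integers} then give
\[
q^{-n}\sum_{f\in\cM_n}\Lambda(f)F(u(f)x)=\int F\,dm_X+O(q^{-L/50}).
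\]
This covers the compact case for $n\geq2$. In the modular case, Proposition \ref{prop.cusp} covers the remaining $L\geq0$, and the theorem is trivial for $L<0$. Finally, proper prime powers have total $\Lambda$-weight $O(q^{n/2})$ in $\cM_n$. So the left-hand side differs from the average over $\cP_n$ by $O(q^{-n/2})$.
\end{proof}

Corollary \ref{cor.margulis} follows because $C_c^\infty(X)$ is dense in $C_c(X)$.

\section{Proof of Proposition \ref{prop.geom}}\label{sec.geom}

\subsection{A variety with an action of the symmetric group}
By linearity, we may assume that
\[
F(g\Gamma)=\#\{\gamma\in\Gamma:g\gamma\in\pm G_rg_0\}
\]
for some $g_0\in G$, where $r$ is so large that
\begin{equation}\label{eq.rigid}
g_0\cD g_0^{-1}\cap\tau^r\Mat_2(O)=\{0\}.
\end{equation}
This condition is linear, so it persists over extensions of $\F$. Note that $\pm G_r$ is the norm one group of the order $O+\tau^r\Mat_2(O)$.

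For $z=(z_1,\dots,z_n)\in\A^n$ put
\[
f_z=\prod_i(t-z_i),\qquad\sigma_z=\tau^nf_z=\prod_i(1-z_i\tau).
\]
Let $V_1$ be the variety over $\F$ whose points over an extension $\F'$ are the pairs $(z,\gamma)$ with $z\in\F'^n$ and $\gamma\in\cD\otimes_\F\F'$ such that
\begin{equation}\label{eq.V1}
\det\gamma=1,\qquad u(f_z)\tilde x\gamma g_0^{-1}\in\F'[[\tau]]+\tau^r\Mat_2(\F'[[\tau]]).
\end{equation}
Since $\|\tilde x\|\ll q^n$, these conditions force $\|\gamma\|\ll q^{2n}$. So $\gamma$ is described by at most $8n+O(1)$ coordinates. The conditions \eqref{eq.V1} amount to at most $C_2n+O(1)$ equations of degree at most two in the coefficients of $f_z$ and $\gamma$, with $C_2$ absolute. The group $S_n$ acts on $V_1$ by permuting the $z_i$.

\begin{proposition}\label{prop.trivial}
The action of $S_n$ on $H^j_c(V_1)$ is trivial for $j\geq2n-L/3+O(1)$.
\end{proposition}

\subsection{Degeneration to a cone}

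\subsubsection{A family of orders}
For a scalar $\lambda$, let $\rot_\lambda$ be the substitution $\tau\mapsto\lambda\tau$. Put $y=d_n^{-1}\tilde x$ and $\cL=y\cD y^{-1}$. As an $A$-lattice in $\Mat_2(K)$, the order $\cL$ has a reduced basis $l_1,\dots,l_4$. This means that, with $\|l_i\|=q^{n_i}$,
\[
\Big\|\sum_ip_il_i\Big\|=\max_i|p_i|q^{n_i}\qquad(p_i\in A).
\]
Equivalently, the leading coefficient matrices of the $l_i$ form a basis of $\Mat_2(\F)$.

Let $\lambda$ be a variable. The elements $\lambda^{n_i}\rot_\lambda(l_i)$ have coefficients in $\F[\lambda]$, and they form a basis of $\Mat_2(\F[\lambda]((\tau)))$. Let $\cL_\lambda$ be their span over $\F[\lambda,t]$. In a relation $l_il_j=\sum p_sl_s$ we have $\deg p_s+n_s\leq n_i+n_j$, so $\cL_\lambda$ is closed under multiplication. For the same reason it contains $1$, and trace and determinant take values in $\F[\lambda,t]$ on it. Its fibre at $\lambda=1$ is $\cL$. Its fibre $\cL_0$ at $\lambda=0$ is spanned by the leading terms of the elements of $\cL$.

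\begin{lemma}\label{lem.model}
There are $k_0\in\SL_2(\F)$ and an integer $c=O(1)$, $c\geq0$, such that
\[
\cL_0\supset t^c\,\delta\Mat_2(A)\delta^{-1},\qquad\delta=k_0\diag(\tau^{n-L},\tau^L).
\]
\end{lemma}

\begin{proof}
In the modular case $\cL\supset Ny\Mat_2(A)y^{-1}$. Insert \eqref{eq.reduction} and take leading terms. This gives the claim with $c=\deg N$ and $k_0=k\bmod\tau$.

In the compact case $y$ lies, up to scalars and right multiplication by $\Gamma$, in a fixed compact subset of $\GL_2(K)$. So the $n_i$ are bounded, and $\cL_0\supset t^{c-1}\Mat_2(A)$ for a fixed $c$. As $n-2L\leq1$, we can take $k_0=1$.
\end{proof}

\subsubsection{The moduli stack}
For an $\F[\lambda]$-algebra $S$, put
\[
\cO_S=d_n^{-1}\big(S[[\tau]]+\tau^r\Mat_2(S[[\tau]])\big)d_n.
\]
Glue $\cL_\lambda$, over the affine $t$-line, to $\cO_{\F[\lambda]}$ at $t=\infty$. We get a locally free sheaf of algebras on $\Pone\times\A^1_\lambda$. Its elements of determinant one form an affine group scheme $\cG$. This is smooth, because the derivative of $\det$ in the scalar direction is $2\neq0$.

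Let $\fX\to\A^1_\lambda$ be the stack of $\cG$-torsors on $\Pone$. It is an algebraic stack, locally of finite type, with affine diagonal \cite[Theorem 1.3]{HR}. As in the case of a single curve \cite[Proposition 1]{Hei}, it is smooth over $\A^1_\lambda$, since obstructions lie in $H^2(\Pone,\ad E)=0$. The tangent space to the fibre at $E$ is $H^1(\Pone,\ad E)$. The relative dimension $d=-\chi(\ad E)$ is constant, because the adjoint action has determinant one. For sheaves on stacks we refer to \cite{LO}.

Each $g\in\SL_2(S((\tau)))$ defines a point $E_g\in\fX(S)$: glue the right module $\cL_\lambda\otimes S$ to $g^{-1}\cO_S$. The isomorphisms $E_g\to E_{g'}$ are the elements
\begin{equation}\label{eq.isom}
\gamma\in\cL_\lambda\otimes S\quad\text{with}\quad\det\gamma=1,\quad g'\gamma g^{-1}\in\cO_S.
\end{equation}
For invertible $\lambda'$, the map $\rot_{\lambda'}$ preserves $\cO_S$ and sends $\cL_\lambda$ to $\cL_{\lambda'\lambda}$. So $\Gm$ acts on $\fX$, sending $(\lambda,E_g)$ to $(\lambda'\lambda,E_{\rot_{\lambda'}g})$.

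\subsubsection{Two equivariant maps}
Let $Z=\A^n\times\A^1$, with the scaling action of $\Gm$, and let $g_1=d_n^{-1}g_0\tilde x^{-1}d_n$. Define
\begin{align*}
\Psi&:Z\to\fX,&(z,\lambda)&\mapsto(\lambda,E_{u(\sigma_z)}),\\
\iota&:\Gm\to\fX,&\lambda&\mapsto(\lambda,E_{\rot_\lambda g_1}).
\end{align*}
Both are equivariant, since $\rot_{\lambda'}\sigma_z=\sigma_{\lambda'z}$. The map $\Psi$ factors through $Z/S_n$. By \eqref{eq.rigid} and \eqref{eq.isom}, the points $\iota(\lambda)$ have automorphism group $\{\pm1\}$ and no infinitesimal automorphisms. Hence $\iota$ is representable and quasi-finite, and $d\geq0$.

Let $V=Z\times_\fX\Gm$. Since $d_nu(\sigma_z)d_n^{-1}=u(f_z)$, we have
\[
g_1\,(y\gamma^{-1}y^{-1})\,u(\sigma_z)^{-1}=d_n^{-1}\big(u(f_z)\tilde x\gamma g_0^{-1}\big)^{-1}d_n .
\]
By \eqref{eq.isom}, the fibre of $V$ over $\lambda=1$ is therefore $V_1$. The action of $\Gm$ gives an $S_n$-equivariant isomorphism $V\simeq V_1\times\Gm$.

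Let $W\subset Z$ be the closed set where $\Psi$ is not smooth, and let $W_0$ be its fibre over $\lambda=0$. The following key estimate is proved in Section \ref{sec.crit}.

\begin{proposition}\label{prop.crit}
We have $\dim W_0\leq n-L/3+O(1)$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop.trivial}}
The set $W$ is stable under $S_n$ and $\Gm$. Each of its irreducible components is a cone and so meets $\{\lambda=0\}$. Thus $w=\max(0,\dim W)$ satisfies
\[
w\leq n-L/3+O(1).
\]
Let $V^\circ\subset V$ be the preimage of $Z\setminus W$. It is smooth over $\Gm$, and hence smooth of pure dimension $D=n+1-d\leq n+1$. Consider the complex $\cK=\Psi^*R\iota_*\Ql$ on $Z$. By smooth base change,
\begin{equation}\label{eq.basechange}
H^i(V^\circ)=H^i(Z\setminus W,\cK).
\end{equation}

We claim that $\cK\in{}^pD^{\geq D}(Z)$. This is local in the \'etale topology of $Z$, so we may lift $\Psi$ to a smooth chart $M\to\fX$. The space $M\times_\fX\Gm$ is smooth of dimension $\dim M-d$ and is quasi-finite over $M$. By (E1), the restriction of $R\iota_*\Ql$ to $M$ lies in ${}^pD^{\geq\dim M-d}$. The claim follows from (E2).

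By (E3), the restriction map $H^i(Z,\cK)\to H^i(Z\setminus W,\cK)$ is onto for $i\leq D-w-2$. The complex $\cK$ is $\Gm$-equivariant, so (E4) identifies $H^i(Z,\cK)$ with the stalk at the origin. The group $S_n$ acts trivially on this stalk, because it fixes the origin and $\cK$ is pulled back from $Z/S_n$. In view of \eqref{eq.basechange}, it acts trivially on $H^i(V^\circ)$ for $i\leq D-w-2$.

By Poincar\'e duality, $S_n$ acts trivially on $H^j_c(V^\circ)$ for $j\geq D+w+2$. Since $\dim(V\setminus V^\circ)\leq w$, the map $H^j_c(V^\circ)\to H^j_c(V)$ is onto for $j>2w$. As $D,w\leq n+1$, the action on $H^j_c(V)$ is trivial for $j\geq n+w+3$. By the K\"unneth formula, $H^j_c(V_1)$ is a summand of $H^{j+2}_c(V)$. So the action on $H^j_c(V_1)$ is trivial for $j\geq n+w+1$. \qed

\subsection{End of the proof: counting points}
For $m\geq1$ and $f\in\F_{q^m}[t]$ monic of degree $n$, let $F_m(f)$ be the number of $\gamma$ defined over $\F_{q^m}$ that satisfy \eqref{eq.V1} with $f$ in place of $f_z$. Put
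\[
\Sigma_m=\sum_f(\Lambda(f)-1)F_m(f),
\]
where $\Lambda$ is the von Mangoldt function of $\F_{q^m}[t]$. We have to bound $\Sigma_1$.

\subsubsection{The order of growth in $m$}
For $\pi\in S_n$, let $N_m(\pi)$ be the number of fixed points of $\pi\circ\mathrm{Frob}^m$ on $V_1$. If $\pi$ is an $n$-cycle, the orderings of the roots of $f$ fixed by this map correspond to the elements of $\F_{q^{mn}}$ with characteristic polynomial $f$. There are $\Lambda(f)$ of them, so $N_m(\pi)=\sum\Lambda(f)F_m(f)$. The average of $N_m$ over $S_n$ is $\sum F_m(f)$.

Apply the Lefschetz trace formula to the difference. The cohomology groups on which $S_n$ acts trivially cancel. By Deligne's theorem \cite{Del}, Frobenius has eigenvalues of absolute value at most $q^{j/2}$ on $H^j_c(V_1)$. So Proposition \ref{prop.trivial} gives
\begin{equation}\label{eq.growth}
|\Sigma_m|\leq C(n,x)\,\Theta^m\quad\text{for all }m\geq1,\qquad\Theta=q^{n-L/6+O(1)},
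\end{equation}
with a constant $C(n,x)$ that we do not control.

\subsubsection{The number of eigenvalues}
We remove this constant by writing $\Sigma_m$ in terms of exponential sums of bounded degree. Recall that $\Lambda(f)=\sum_{f=gh}\mu(g)\deg h$. Let $\chi_m$ be the quadratic character of $\F_{q^m}$ and $\mathfrak g_m$ the quadratic Gauss sum.

Let $g$ be monic and squarefree of degree $j\geq1$. Pellet's formula, used to similar effect in \cite{SS}, states that $\mu(g)=(-1)^j\chi_m(\operatorname{disc}g)$. The trace form of the algebra $\F_{q^m}[t]/g$ has determinant $\operatorname{disc}g$, and $-\mathfrak g_m=(-\mathfrak g_1)^m$ by the Hasse--Davenport relation. Therefore
\[
\mu(g)=(-\mathfrak g_1)^{-mj}\sum_{\deg v<j}\psi_m\big(\tr(v^2\bmod g)\big).
\]
The trace is the coefficient of $t^{j-1}$ in the polynomial $p_2$ determined by
\[
g'v^2=p_1g+p_2,\qquad\deg p_2<j.
\]
Moreover, $g$ is squarefree if and only if $p_3g+p_4g'=1$ has a solution with $\deg p_4<j$, and the solution is then unique.

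Take the coefficients of $f,g,h,v,\gamma,p_1,\dots,p_4$ as variables. All the relations above, together with \eqref{eq.V1}, have degree at most three. Detect each of them by summing an additive character over one more variable. This expresses $\Sigma_m$ as an integer combination, with coefficients of total size $O(n^2)$, of sums
\[
\beta^m\sum_{\mathbf v\in\F_{q^m}^M}\psi_m(P(\mathbf v)),\qquad\deg P\leq4,\quad M\leq C_3n+O(1).
\]
Here $\beta$ and $P$ do not depend on $m$, and $C_3$ is absolute. By (E5), $\Sigma_m=\sum_jc_j\alpha_j^m$ with distinct $\alpha_j\neq0$, nonzero integers $c_j$, and $\sum|c_j|\ll C_0^n$ for an absolute constant $C_0$.

By \eqref{eq.growth}, the series $\sum_m\Sigma_mT^m$ has no pole in $|T|<1/\Theta$. Hence $|\alpha_j|\leq\Theta$ for all $j$, and $|\Sigma_1|\ll C_0^n\Theta$. This proves Proposition \ref{prop.geom}. \qed

\section{Proof of Proposition \ref{prop.crit}}\label{sec.crit}

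In this section we work over $\overline\F$, and $A,O,K$ denote $\overline\F[t]$, $\overline\F[[\tau]]$, $\overline\F((\tau))$. Put $R=r+c$, with $c$ as in Lemma \ref{lem.model}. We may assume $L>R$.

The map $z\mapsto\sigma_z$ is finite, so it suffices to bound the dimension of the set of $\sigma=\sigma_z$ with $z\in W_0$. All the sets we count are constructible in finite-dimensional vector spaces. We often use that, for $s\leq n$, the $\sigma$ in a ball of radius $q^{-s}$ form a set of dimension at most $n-s+1$.

\subsection{Higgs fields}
Let $z\in W_0$, $f=f_z$ and $\sigma=\sigma_z$. Let $\mathfrak l$ be the trace zero part of $\cL_0\otimes\overline\F$. After conjugation by $d_nu(\sigma)$, the tangent space to the fibre of $\fX$ at $\Psi(z,0)$ is
\[
\fsl_2(K)\big/\big(\Ad(d_nu(\sigma))\mathfrak l+\tau^r\fsl_2(O)\big).
\]
The differential of $\Psi$ sends $\partial/\partial z_i$ to the class of the strictly upper triangular matrix with entry $\pm f/(t-z_i)$. It is not onto, because $\Psi$ is not smooth at $(z,0)$. So some nonzero $\eta\in\fsl_2(K)$ annihilates these classes and the denominator above, under the pairing $\res\tr(\eta\,\cdot\,)$.

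The annihilator of $\tau^r\fsl_2(O)$ is $\tau^{2-r}\fsl_2(O)$, and $\fsl_2(A)$ is its own annihilator. Put $g=d_nu(\sigma)\delta\in\SL_2(K)$. By Lemma \ref{lem.model},
\[
t^c\eta=g\theta g^{-1},\qquad0\neq\theta=\begin{pmatrix}b&b_+\\b_-&-b\end{pmatrix}\in\fsl_2(A),\qquad\|g\theta g^{-1}\|\leq q^R.
\]
In particular, the polynomial
\[
\Delta=b^2+b_+b_-
\]
has degree at most $2R$.

Let $\xi$ be the lower left entry of $g\theta g^{-1}$. Suppose $f$ has $n-h$ distinct roots, and let $f_1$ be the quotient of $f$ by its radical, so that $\deg f_1=h$. The polynomials $f/(t-z_i)$ span the multiples of $f_1$ of degree less than $n$. The remaining condition on $\eta$ thus says that $|\{\tau^c\xi f_1\}|<q^{h-n}$, whence
\begin{equation}\label{eq.xi}
|\xi-t^cp_0/f_1|<q^{c-n}\quad\text{for some }p_0\in A\text{ with }\deg p_0\leq h+r.
\end{equation}
The pair $(f_1,p_0)$ depends on $2h+O(1)$ parameters.

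\subsection{A binary quadratic form}
Write $k_0=\left(\begin{smallmatrix}\alpha&\beta\\\alpha'&\beta'\end{smallmatrix}\right)$. Multiplying $k_0$ on the right by a constant upper unipotent matrix does not change $\delta\Mat_2(A)\delta^{-1}$, because $n-L\geq L$. So we may assume from the start that $\alpha'=0$ or $\beta'=0$.

The rows of $u(\sigma)k_0\in\SL_2(O)$ are
\[
w_1=(P_1,P_2)=(\alpha+\sigma\alpha',\ \beta+\sigma\beta'),\qquad w_2=(\alpha',\beta').
\]
Consider the quadratic form
\[
\fq(X,Y)=-b_+\tau^{2n-2L}X^2+2b\,\tau^nXY+b_-\tau^{2L}Y^2,
\]
and denote its polarization by $\fq(\cdot,\cdot)$. Multiplying out gives
\[
g\theta g^{-1}=\begin{pmatrix}t^n\fq(w_1,w_2)&-t^{2n}\fq(w_1)\\\fq(w_2)&-t^n\fq(w_1,w_2)\end{pmatrix}.
\]
Consequently
\begin{equation}\label{eq.form}
\fq(w_2)=\xi,\qquad|\fq(w_1,w_2)|\leq q^{R-n},\qquad|\fq(w_1)|\leq q^{R-2n}.
\end{equation}

Let $q^{-i}$ be the largest absolute value of a coefficient of $\fq$. It is unchanged by substitutions in $\SL_2(O)$. So $i\geq-R$, and $|\xi|=q^{-i}$ whenever $i<n-R$. Also
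\begin{equation}\label{eq.degrees}
\deg b_+\leq2n-2L-i,\qquad\deg b\leq n-i,\qquad\deg b_-\leq2L-i.
\end{equation}

As a polynomial in $\sigma$, the expression $\fq(w_1)$ has degree at most two, and its largest coefficient has size $q^{-i}$. Factoring it and using \eqref{eq.form}, we see that $\sigma$ lies in one of two balls of radius $q^{(R+i)/2-n}$ determined by $\theta$. Thus
\begin{equation}\label{eq.sigma}
\text{for fixed $\theta$, the possible $\sigma$ have dimension at most $i/2+O(1)$.}
\end{equation}

\subsection{The dimension count}
We fix $h$ and $i$, and distinguish three cases. Note that $b_-\neq0$ implies $i\leq2L$.

\smallskip
\noindent\textit{Case 1: $b_-\neq0$ and $i<n-R$.} If $\alpha'=0$, put $b_*=b_-$ and $D=2L$. If $\beta'=0$, put $b_*=b_+$ and $D=2n-2L$. In both cases $b_*$ is a nonzero constant multiple of $t^D\xi$, and so has degree $D-i$. By \eqref{eq.xi}, it depends on at most $2h+\max(0,D-n)+O(1)$ parameters.

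Fix $b_*$ and $\Delta$; the latter depends on $O(1)$ parameters. Then $b^2\equiv\Delta\pmod{b_*}$. If $b,\tilde b$ are two solutions and $(t-\zeta)^v$ divides $b_*$, then $(t-\zeta)^{\lceil v/2\rceil}$ divides $b-\tilde b$ or $b+\tilde b$. So $b$ lies in finitely many classes modulo a polynomial of degree at least $(D-i)/2$. By \eqref{eq.degrees}, and since $D+i\leq2n$, it depends on at most $n-(D+i)/2+1$ parameters. The third entry of $\theta$ is determined by $\Delta$. With \eqref{eq.sigma}, the dimension of the set of $\sigma$ is at most
\[
2h+\max(0,D-n)+n-D/2+O(1)=2h+n-L+O(1)
\]
for either value of $D$.

On the other hand, the polynomials with $n-h$ distinct roots form a set of dimension $n-h$. The smaller of the two bounds is at most $n-L/3+O(1)$.

\smallskip
\noindent\textit{Case 2: $b_-\neq0$ and $i\geq n-R$.} Here $n-R\leq i\leq2L\leq n$. By \eqref{eq.degrees}, all entries of $\theta$ have degree at most $2R$. By \eqref{eq.sigma}, the dimension is at most $n/2+O(1)\leq n-L+O(1)$.

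\smallskip
\noindent\textit{Case 3: $b_-=0$.} Then $b^2=\Delta$, so $\deg b\leq R$. If $|P_1|<q^{-L/2}$, then $\alpha'\neq0$ and $\sigma$ lies in a fixed ball of radius $q^{-L/2}$. Otherwise, the last inequality in \eqref{eq.form} gives
\[
\big|b_+-2b\,t^{n-2L}P_2/P_1\big|\leq q^{R-2L}|P_1|^{-2}\leq q^{R-L}<1.
\]
This forces $b\neq0$, since $\theta\neq0$. It also gives $\deg b_+\leq n-3L/2+R$. For fixed $b$ and $b_+$, it confines $P_2/P_1$ to a ball of radius $q^{R+L-n}$. The map $\sigma\mapsto P_2/P_1$ does not decrease distances, because $\det k_0=1$ and $|P_1|\leq1$. So $\sigma$ depends on at most $L+O(1)$ further parameters. In both situations the dimension is at most $n-L/2+O(1)$.

\smallskip
There are finitely many values of $h$ and $i$, so the proposition follows. \qed

\section{Orbits close to compact horocycles}\label{sec.cusp}

Here we prove Proposition \ref{prop.cusp}. We may assume that $L$, and hence $n$, exceeds any given constant. Set
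\[
B=q^{\lfloor n/10^4\rfloor},\qquad H=B^{100},\qquad U=H^{10}.
\]
Then $q^L\leq B^{1/500}$ and $U^{10}\leq q^n$. Partition $\cM_n$ into $H^2$ intervals $I$ of length $q^n/H^2$. Let $F$ have level $r$.

\subsection{Fourier expansion}
Since $\Gamma$ is normal in $\SL_2(A)$, we may replace $F$ by one of finitely many right translates and assume $\gamma'=1$ in \eqref{eq.reduction}. Write $k=\left(\begin{smallmatrix}\alpha&\beta\\\alpha'&\beta'\end{smallmatrix}\right)$. For $f\in\cM_n$ put $\sigma=\tau^nf$, $P_1=\alpha+\sigma\alpha'$ and $P_2=\beta+\sigma\beta'$. When $P_1\neq0$,
\[
u(f)\tilde x=\begin{pmatrix}1&0\\\omega&1\end{pmatrix}\begin{pmatrix}\rho&0\\0&\rho^{-1}\end{pmatrix}u(b),
\]
where
\[
\omega(f)=\frac{\tau^n\alpha'}{P_1},\qquad\rho(f)=t^LP_1,\qquad b(f)=t^{n-2L}\frac{P_2}{P_1}.
\]

On each $I$, the quantities $\sigma$ and $P_1$ vary by less than $H^{-2}$. Call $I$ \textbf{regular} if $|P_1|\geq q^{-L/2}$ on $I$. If $|P_1|<1$ somewhere, then $|\alpha'|=1$. So the proportion of non-regular intervals is $O(q^{-L/2})$. By Lemma \ref{lem.RH}, the average of $\Lambda$ over any $I$ is $1+O(nH^2q^{-n/2})$. Hence the non-regular intervals contribute $O(q^{-L/2})$, and we discard them.

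On a regular $I$ we have $|\omega|\leq q^{L/2-n}$. Also $\rho$ equals a constant $\rho_I=\rho(f_I)$, with $f_I\in I$, up to a factor in $1+\tau^rO$, and $q^{L/2}\leq|\rho_I|\leq q^L$. Thus
\[
F(u(f)x)=F\big(\diag(\rho_I,\rho_I^{-1})\,u(b(f))\,\Gamma\big).
\]
As a function of $b$, the right-hand side is invariant under translation by $NA$ and by $\rho_I^{-2}\tau^rO$. Therefore
\[
F(u(f)x)=c_I(0)+\sum_{\nu\in\mathcal N_I}c_I(\nu)\,e(\nu b(f)),
\]
where $\mathcal N_I$ is the set of nonzero $\nu\in N^{-1}A$ with $|\nu|\leq q^r|\rho_I|^2$. Altogether $O(q^{2L})$ frequencies $\nu$ occur.

Apply Lemma \ref{lem.twisted} with $q^m=|\rho_I|$, to starting points in $u(K)\Gamma$, which have height $0$, and to the finitely many translates of $F$ by diagonal units. We obtain
\[
c_I(0)=\int F\,dm_X+O(q^{-L/100}),\qquad c_I(\nu)\ll q^{-L/100}\quad(\nu\neq0).
\]
Let $E_I(\nu)$ be the average of $\Lambda(f)e(\nu b(f))$ over $I$. It now suffices to prove that
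\begin{equation}\label{eq.goal}
H^{-2}\sum_{I\text{ regular}}\ \sum_{\nu\in\mathcal N_I}|E_I(\nu)|\ll q^{L/200}.
\end{equation}

\subsection{Three kinds of pairs}
Let $I$ be regular and $\nu\in\mathcal N_I$. Put $\Phi=\nu b$ and
\[
\theta(f)=\frac{\nu}{\rho(f)^2},\qquad\kappa(f)=\theta(f)\big(1-2f\omega(f)\big)=\nu\tau^{2L}\,\frac{2\alpha-P_1}{P_1^3}.
\]
Since $\det k=1$, we have the exact formula
\begin{equation}\label{eq.taylor}
\Phi(f+h)-\Phi(f)=\frac{\theta(f)h}{1+\omega(f)h}.
\end{equation}
On $I$ we have $|\theta|\leq q^r$ and $|\kappa-\theta|\ll q^{L/2}|\alpha'|$. Both $\theta$ and $\kappa$ vary on $I$ by $O(q^LH^{-2})$, which is less than $1/(HB)$. So the following definitions do not depend on the choice of $f\in I$. The pair $(I,\nu)$ is:
\begin{itemize}
\item \textbf{major} if $|\{Q\theta\}|<B^{-10}$ for some monic $Q$ with $|Q|\leq B$;
\item \textbf{exceptional} if it is not major, but $|\{Q\kappa\}|<1/H$ for some monic $Q$ with $|Q|\leq B$;
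\item \textbf{minor} otherwise.
\end{itemize}

\subsubsection{Exceptional pairs}
For such a pair, $|Q(\kappa-\theta)|\geq B^{-10}$, so $|\alpha'|\geq B^{-12}$. Moreover $\kappa$ is within $1/H$ of one of at most $B^3$ fractions $\kappa_0$, namely those of size $O(q^{L/2})$ with denominator at most $B$. Then
\[
|\kappa_0P_1^3+\nu\tau^{2L}P_1-2\alpha\nu\tau^{2L}|<1/H.
\]
This polynomial in $P_1\in O$ has a coefficient of size $\gg q^{-2L}$. So $P_1$ lies in one of three balls of radius at most $B^{-33}$, and $\sigma$ in one of three balls of radius at most $B^{-21}$. For each $\nu$, the proportion of exceptional $I$ is therefore $O(B^{-18})$. As $|E_I(\nu)|\leq n$, these pairs contribute $O(1)$ to \eqref{eq.goal}.

\subsubsection{Minor pairs}
We show that $E_I(\nu)\ll n^3B^{-1/2}$, so that minor pairs also contribute $O(1)$. Let the subscripts $\leq$ and $>$ denote restriction to polynomials of size at most $U$ and greater than $U$. On $\cM_n$, Vaughan's identity reads
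\[
\Lambda=\mu_\leq*\deg-\mu_\leq*\Lambda_\leq*1+\mu_>*\Lambda_>*1.
\]
It writes $|I|E_I(\nu)$ as a sum of $O(n)$ terms
\[
T=\sum_{\substack{d\in\cM_j,\ m\in\cM_{n-j}\\dm\in I}}a_1(d)\,a_2(m)\,e(\Phi(dm)),\qquad|a_1|,|a_2|\leq n.
\]
In each term, either $q^j\leq U$ and $a_2$ is constant, or $q^j,q^{n-j}>U$. Each sum has $|I|$ summands.

We use the following remark. If a subspace of $\{d\in A:|d|<J\}$ has no nonzero element of size at most $B$, then it is zero or has index at least $qB$.

Suppose first that $q^j\leq U$. Divide $I$ into intervals $I'$ of length $q^n/H^{12}$. For $|d|\leq U$, the function $d\theta$ varies on $I'$ by less than $B^{-10}$. For fixed $d$, divide $\{m:dm\in I'\}$ into intervals of length $B^{10}$. On each of these, \eqref{eq.taylor} shows that $e(\Phi(dm))$ is a constant times $e(\theta dm)$, with $\theta$ evaluated at a point of $I'$. By \eqref{eq.orth}, the sum over $m$ vanishes unless $|\{d\theta\}|<B^{-10}$. This condition on $d$ depends only on $I'$, and it is linear. Since the pair is not major, the remark shows that it holds for a proportion at most $1/B$ of $\cM_j$. So $|T|\leq n^2|I|/B$.

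Suppose now that $q^j,q^{n-j}>U$. Divide the range of $(d,m)$ into boxes $(d_0+d',m_0+m')$ with $|d'|,|m'|<H$. On a box, $dm$ varies by less than $q^n/H^9$, so the condition $dm\in I$ holds on all of it or on none of it. Put $f=d_0m_0$, $s_1=d'/d_0$ and $s_2=m'/m_0$, and expand \eqref{eq.taylor} with $h=f(s_1+s_2+s_1s_2)$.

The term in $s_1s_2$ is $\kappa(f)d'm'$. The coefficient of $s_1^{i_1}s_2^{i_2}$ has size at most $q^{r+n+(i_1+i_2-1)L/2}$. We also have $q^n|s_1s_2|<H^2$ and $|s_1|,|s_2|<H^{-9}$. So all other terms involving both variables lie in $\tau^2O$. On the box, therefore,
\[
e(\Phi(dm))=\epsilon_1(d')\,\epsilon_2(m')\,e(\kappa(f)d'm'),\qquad|\epsilon_1|=|\epsilon_2|=1.
\]
By Cauchy--Schwarz and \eqref{eq.orth}, the sum over the box is at most $n^2H^2(Y/H)^{1/2}$, where $Y$ is the number of $|d'|<H$ with $|\{\kappa(f)d'\}|<1/H$. For a minor pair the remark gives $Y\leq H/B$. So $|T|\leq n^2|I|B^{-1/2}$.

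\subsubsection{Major pairs}
Let $Q=Q(I,\nu)$ have least degree in the definition, and let $p$ be the polynomial part of $Q\theta$. Then $(p,Q)=1$. By \eqref{eq.taylor},
\begin{equation}\label{eq.major}
e(\Phi(f+h))=e(\Phi(f))\,e(ph/Q)\qquad(f\in I,\ |h|<|Q|B^{10}).
\end{equation}
Let $E^\flat_I(\nu)$ be defined like $E_I(\nu)$, with $\Lambda_Q$ in place of $\Lambda$. By \eqref{eq.major}, it is an average of Ramanujan sums, and $|E_I^\flat(\nu)|\leq1/\varphi(Q)$.

Fix $\nu$ and $Q$. Let $w$ equal $\epsilon_Ie(\Phi)$ on each major $I$ with $Q(I,\nu)=Q$, and $0$ elsewhere. Here the $\epsilon_I$ are arbitrary numbers of modulus one. By \eqref{eq.major}, Lemma \ref{lem.RH} applies to $w$ with $J=B^{10}$. A suitable choice of the $\epsilon_I$ gives
\[
H^{-2}\sum_{I:\ Q(I,\nu)=Q}|E_I(\nu)-E_I^\flat(\nu)|\ll nB^{-5}.
\]
The sum of these errors over $Q$ and $\nu$ is $O(1)$. To prove \eqref{eq.goal}, it remains to show that for each regular $I$,
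\begin{equation}\label{eq.last}
\sum_{\nu:\ (I,\nu)\text{ major}}\frac1{\varphi(Q(I,\nu))}\ll q^{L/200}.
\end{equation}

Since $\varphi(Q)\gg|Q|^{2/3}$, the terms with $|Q|>q^{3L}$ contribute $O(1)$. For the other terms, write $\nu=\nu'/N$ with $\nu'\in A$, and put $\theta_0=1/(N\rho_I^2)$. Then
\[
\Big|\theta_0-\frac p{Q\nu'}\Big|<B^{-10},\qquad|Q\nu'|\ll q^{5L}.
\]
Distinct fractions with such denominators differ by more than $B^{-10}$. So all the fractions $p/(Q\nu')$ are equal to one reduced fraction $p_0/Q_0$ with $|Q_0|\ll q^{5L}$. It is nonzero, because $|\theta_0|\gg q^{-2L}$.

Thus $p/Q=\nu'p_0/Q_0$. It follows that $Q$ divides $Q_0$ and that $p/Q$ determines $\nu$. Since $|p/Q|\leq q^r$, each $Q$ occurs for at most $q^{r+1}\varphi(Q)$ values of $\nu$. The remaining part of the sum in \eqref{eq.last} is therefore at most $q^{r+1}$ times the number of monic divisors of $Q_0$. By the divisor bound, this is $O(q^{L/200})$. This proves \eqref{eq.last}, and with it Proposition \ref{prop.cusp}. \qed

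\end{document}
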